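# Proof of a trimer superfluid phase in the Bose-Hubbard model with atom, pair and trimer tunneling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bose-Hubbard model with explicit trimer tunneling and at most three atoms per site has a trimer superfluid phase. Atom tunneling and both density-dependent tunneling terms may be nonzero. At low density of trimers, or of trimer holes, a positive fraction of them is condensed in the thermodynamic limit. This holds in the ground state in every dimension $d\ge2$, and at a positive, volume-independent temperature for $d\ge3$. In the same region the atom and pair correlations decay exponentially, and winding numbers not divisible by three are exponentially rare. The onset of the phase is located up to an error of second order in the atom and pair tunneling.

## I. Introduction

Zhang, Li, Zhang, Duan and Scott [1] derived a Bose-Hubbard model in which photoassociation moves three atoms at once. Using mean-field theory and simulations of chains, they identified a trimer superfluid (TSF), with trimer coherence but no atom or pair coherence. Mean-field and Monte Carlo evidence on two-dimensional lattices followed [2]. Does this phase exist in the exact model in infinite volume?

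The classical proofs of lattice condensation use reflection positivity at half filling [3]. They need a particle-hole symmetry, which the atom tunneling, with matrix elements $1,\sqrt2,\sqrt3$, destroys. Jin, Li and Zhou [4] established quartet order for a fermionic parent model and a related family. OpenAI [5] proved condensation of dilute hard spheres in three dimensions. None of these results covers the model of Ref. [1].

In the present work we prove that the TSF exists with all tunneling terms of Ref. [1] retained. The broad strategy is that of Ref. [5]: rematch short world lines along a route, avoid bad cells, and average over routes before taking a second moment. It builds on unpredictable paths [6] and their later applications [7]. The new points are the treatment of particles that can dissociate, an exact reduction to integer flows, and the use of imaginary time as a third direction for $d=2$. No result of Ref. [5] is assumed.

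Section II states the model and results, and Sec. III collects the methods. Section IV treats atom correlations and winding numbers. Section V proves trimer order, with four lemmas proved in the appendices. Section VI concludes.

## II. The model

### A. Hamiltonian

On the torus $(\mathbb Z/L\mathbb Z)^d$, with $n_i\le3$ as in Ref. [1], let

$$H=-J\sum_{\langle ij\rangle}(a_i^{\dagger3}a_j^3+{\rm H.c.})-V+\sum_iE_{n_i},\qquad V=\sum_{\langle ij\rangle}V_{ij},$$

$$V_{ij}=(t+t_1n_i^2+t_1n_j^2)a_i^\dagger a_j+t_2(n_i+n_j)a_i^{\dagger2}a_j^2+{\rm H.c.},$$

$$E_n=\tfrac U2n(n-1)+\tfrac W6n(n-1)(n-2)-\mu n .$$

We take $t,t_1,t_2\ge0$ and use units with $6J=1$. Let $\tau$ be the largest matrix element of $V_{ij}$, and put

$$\nu=2d-|E_3|,\qquad \Delta=\min(E_1,E_2)-\min(E_0,E_3).$$

We use only that $V_{ij}$ is symmetric, has entries in $[0,\tau]$, and moves one or two atoms. These properties survive the relabeling $n\to3-n$, so we may assume $E_3\ge0$. For $E_3<0$, "trimer" then means "trimer hole".

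Let $b_i=|0\rangle\langle3|_i=a_i^3/\sqrt6$ and $m_i=b_i^\dagger b_i$. A site with $n_i\in\{1,2\}$ is a *defect*, with projector $D_i$. We write $m(Q)$ and $D(Q)$ for sums over a set $Q$. Then

$$H=K-\nu\sum_im_i+\sum_iu_i-V,\qquad K=\sum_{\langle ij\rangle}K_{ij},\quad K_{ij}=(b_i-b_j)^\dagger(b_i-b_j),\tag{1}$$

where $u_i=E_{n_i}D_i\ge\Delta D_i$.

### B. Results and range of the parameters

Brackets denote the Gibbs state at inverse temperature $\beta$. The ground state is its limit $\beta\to\infty$ at fixed $L$. Constants $c,C>0$ depend only on $d$.

**Theorem 1.** Let $d\ge1$, $\Delta>0$, $\tau\le c\Delta$ and $\beta\Delta\ge C$. Then

$$0\le\langle a_i^{\dagger k}a_j^k\rangle\le Ce^{-|i-j|},\qquad k=1,2 .$$

The probability that some winding number is not a multiple of three is at most $C\beta\Delta L^de^{-L/2}$.

**Theorem 2.** Let $d\ge2$. Put $\sigma=1$ for $d\ge3$ and $\sigma=1/\log(1/\nu)$ for $d=2$. There are $\nu_0,\delta>0$, depending only on $d$, with the following property. Suppose

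$$0<\nu\le\nu_0,\qquad \Delta\ge\sqrt\nu,\qquad \tau^2\le\delta\nu\Delta,\qquad \beta\ge\frac1{\delta\nu^2},\tag{2}$$

and, if $d=2$, also $\beta\ge L/\nu$. Then Theorem 1 applies, and for all $L\ge L_0(\nu)$,

$$c\,\frac\nu\sigma\ \le\ \frac1{L^{2d}}\sum_{i,j}\langle b_i^\dagger b_j\rangle\ \le\ \frac1{L^d}\sum_i\langle m_i\rangle\ \le\ C\,\frac\nu\sigma .\tag{3}$$

Thus the order parameters of Ref. [1] satisfy $C_t>0$ and $C_a=0$ in infinite volume. The condensate fraction is bounded below independently of $\nu$.

The lower edge of the trimer band is $\mu_-=U+W/3-4dJ$. At this edge, $\Delta>0$ exactly when

$$4dJ>U+W/3,\qquad 8dJ>U+2W/3.\tag{4}$$

Whenever (4) holds and $\tau$ is small enough, Theorem 2 gives a TSF on an interval of $\mu$. The same holds at the upper edge, with $W/3$ and $2W/3$ interchanged in (4).

For $d=2$ and $U=0$, condition (4) is $W<24J$. This is the whole range of $W$ reported in Ref. [2], including the photoassociation value $W=12J$. Strong three-body attraction makes $\Delta$ large, so (2) also allows arbitrarily large $t/J$.

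## III. Methods

### A. World lines

The expansion of $Z={\rm Tr}\,e^{-\beta H}$ in the occupation basis is a positive measure on periodic *histories*. Inserted operators appear as *sources*. Jumps generated by $V$ are *$V$-jumps*.

A *piece* is a part of one trimer trajectory that takes part in no $V$-jump. By (1), a piece of duration $s$ has weight $e^{\nu s}$ times the law of the walk $X$ that jumps to each neighbor at rate one. Deleting a piece leaves a history with two sources, and the weight factorizes. The transition kernel of $X$ obeys $p_s\le Cs^{-d/2}$.

### B. Three inequalities

Put $F(H)=-\beta^{-1}\log{\rm Tr}\,e^{-\beta H}$. The Trotter formula and Hölder's inequality give

$$\Big|{\rm Tr}\,\mathcal T\,e^{-\int_0^\beta H_sds}\prod_kO_k\Big|\le\prod_k\|O_k\|\ \exp\Big[-\int_0^\beta F({\rm Re}\,H_s)\,ds\Big].\tag{5}$$

Here $\mathcal T$ orders in time and ${\rm Re}$ is the Hermitian part.

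A quantum channel $\Phi$ on $n$ sites changes the entropy by at most $2n\log4$. The Gibbs variational principle therefore gives, for any Hamiltonians $H,H'$,

$$F(H)\le F(H')+\langle\Phi^*H-H'\rangle_{H'}+2n\log4/\beta .\tag{6}$$

For the identity channel, $n=0$. We often use *defect removal*, with Kraus operators $1-D_i$, $|0\rangle\langle1|$ and $|0\rangle\langle2|$. Its adjoint fixes $b_i$ and $m_i$ and annihilates $u_i$.

Each entry of $V_{ij}$ joins a bond state containing a defect to a nonempty bond state. By Cauchy-Schwarz, for $0<\theta\le1$ and $\tau\le c\theta\Delta$,

$$\pm V_{ij}\le\theta\Delta(D_i+D_j)+\frac{C\tau^2}{\theta\Delta}(m_i+m_j).\tag{7}$$

## IV. Atom correlations and winding numbers

*Proof of Theorem 1.* Divide time into equal intervals of length between $h/\Delta$ and $2h/\Delta$, where $h$ is a large constant. A *slot* is a site times one interval. It is *marked* if it contains a defect or a source.

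Fix a set $S$ of slots without sources. Multiply each history by $\exp(\Delta\int D_i\,ds)$ for every slot of $S$, and by $e^h$ for each incidence of a $V$-jump with such a slot. A marked slot gains at least $e^h$, because a defect persists unless a $V$-jump occurs.

Suppose $n$ slots of $S$ are present at time $s$. Defect removal on their sites, together with (6), gives

$$F(H_s)\ge F(H)-Cn(e^{2h}\tau+1/\beta)$$

for the modified Hamiltonian. By (5), the histories with all of $S$ marked have weight at most

$$6Z\left[e^{-h}\exp\big(Ch(e^{2h}\tau+1/\beta)/\Delta\big)\right]^{|S|}\le6Z\,[e(2d+2)]^{-|S|}.\tag{8}$$

For the last step, fix $h$ and then take $\tau/\Delta$ and $1/(\beta\Delta)$ small. The factor 6 bounds the source operators.

Over a maximal run of marked slots at one site, the net change of $n_i$ is zero modulo 3. Trimer jumps do not change $n_i$ modulo 3, and both ends of a $V$-jump lie in the same cluster of marked slots. The total source charge of each cluster therefore vanishes modulo 3.

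For $k=1,2$, the two sources must then be joined by a self-avoiding path of marked slots. There are at most $(2d+2)^r$ such paths with $r$ steps. Summing (8) over $r\ge|i-j|$ proves the first claim.

Without sources, the $V$-current of each cluster is conserved modulo 3. Its flux modulo 3 is thus the same through all $L$ parallel planes, and a nonzero value forces the cluster to cross all of them. Summing (8) over paths of $\lfloor L/2\rfloor$ steps proves the second claim. ∎

## V. The trimer superfluid

Assume (2). For small $\nu_0$ this implies the hypotheses of Theorem 1. Set

$$T=1/\nu,\qquad \ell=16\lceil\lambda\sqrt T/16\rceil,\qquad \mathcal N=\nu\ell^d/\sigma,$$

where $\lambda$ is a large constant. Here $T$ is an imaginary time. For small $\nu$ we have $\mathcal N\ge\log(1/\nu)$. The symbol $o(1)$ refers to $\nu\to0$ with all constants fixed, and $C_\lambda$ may depend on $\lambda$. Distances are in the maximum norm.

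### A. Local densities and good cells

**Lemma 1.** Let $H'=K-\sum v_im_i+\sum u_i'-V'$, where:

- $\nu/2\le v_i\le2\nu$;
- $u_i'\ge\Delta D_i/2$ is diagonal and supported on defects;
- $V'$ is Hermitian, with bond entries at most three times those of $V$ in modulus.

For $\lambda$ large, $\delta$ small and then $\nu$ small, every cube $Q$ of side $\ell/8$ satisfies

$$c\mathcal N\le\langle m(Q)\rangle_{H'}\le C\mathcal N,\qquad \Delta\langle D(Q)\rangle_{H'}\le C\delta\nu\mathcal N .$$

The constants do not depend on $\lambda$ or $\delta$. (Appendix A.)

Let $n=\lfloor L/(2\ell)\rfloor$. A *cell* is $u=(\bar u,k)$ with $\bar u\in\{0,\dots,n\}^d$. For $d\ge3$ we take $k=0$, and for $d=2$ we take $0\le k\le n$. The cells form a cube $\mathbb L$ of dimension $d'=\max(d,3)$.

The box of $u$ is $\ell\bar u+[0,\ell)^d$ at time $kT$. The concentric cubes of sides $5\ell$ and $9\ell$ are $R_u$ and $R_u^+$.

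An *end class* $v=(\bar v,k')$ has box $\ell\bar v+[-\ell/2,\ell/2)^d$ at time $k'T$. The pair $e=(u,v)$ is an *edge* if $\bar v-\bar u\in\{0,1\}^d$ and $k'-k\in\{1,2\}$. The two boxes overlap spatially in a cube of side $\ell/2$. The concentric cube of side $\ell/4$ is the *core* of $e$.

*Grid times* are the multiples of a number $s_0\in[\sqrt\ell,2\sqrt\ell]$ that divides $T$. The *cross section* of a piece $z$ is the expected number of sites visited by $z-X$. Equivalently, it is $\sum_pP(p+X\text{ meets }z)$.

Consider pieces of duration $T$ or $2T$ that start in the box of $u$ and stay at distance less than $\ell/8$ from their start. Such a piece is *shielded* if all such paths with the same endpoints that avoid the rest of the history have total weight below $c_1\ell^{-d}$.

A cell is *good* if the following hold in $R_u^+\times[kT,(k+2)T]$. Here $N_-=c\mathcal N$ and $N_+=C\mathcal N$.

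- **G1.** At every grid time there are at most $N_+$ trimers. At time $kT$ each core contains at least $N_-$.
- **G2.** The number of $V$-jumps plus $\frac\Delta2\int D(R_u^+)\,ds$ is at most $N_-/8$.
- **G3.** No piece makes more than $8ds_0$ jumps in a grid interval. Every piece spanning one grid interval has cross section at most $C\sigma s_0$.
- **G4.** At most $N_-/8$ pieces starting in the box of $u$ survive to a grid time by which they have moved a distance $\ell/8$.
- **G5.** At most $N_-/4$ pieces are shielded.
- **G6.** In each of the two slabs of duration $T$, at most $\mathcal N^2/\sqrt{\log\ell}$ pairs of distinct spanning pieces have their initial points, or their final points, within $\ell/\log\ell$.

A set of cells is *sparse* if its mutual distances are at least 100.

**Lemma 2.** Given $\varepsilon'>0$, one can choose $\lambda,\delta,c_1$, and then $\nu_0$, so that the following holds. For each $r$ and each sparse set $S$, the probability that G$r$ is the first failing condition at every cell of $S$ is at most $\varepsilon'^{|S|}$. (Appendix B.)

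### B. Reduction to integer flows

We add auxiliary randomness in three steps. The law of the history is unchanged.

*Step 1: candidates.* At each multiple of $T$, give every trimer an independent label $0,1,2$ with probabilities $1-2\kappa,\kappa,\kappa$. Here $\kappa=\lambda'/\mathcal N$, with $\lambda'$ a large constant.

A *candidate* on $e=(u,v)$ is a piece in $R_u$ running from the box of $u$ to that of $v$. Its initial label must equal its duration divided by $T$, and its later labels, including the final one, must be zero. Candidates are therefore disjoint. Their endpoints are *anchors*.

Freeze the anchors and everything outside the candidates, except the values of the nonzero labels at the start anchors. Now match start anchors to end anchors by any paths on edges, confined as above and avoiding each other and the frozen part. The result is a history with exactly these paths as candidates. No new candidate can arise, because it would have to pass a nonzero label.

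Let $g(p,q)$ be the total weight of such paths from $p$ to $q$ that avoid the frozen part, including the factor $1-2\kappa$ for an intermediate label. Let $\Pi_{pq}$ be their normalized law. Note that $g\le C_\lambda\ell^{-d}$.

An anchor is *open* if a walk from it has probability at least $c_2$ of avoiding the frozen part and staying within distance $\ell/4$ for time $T/4$. The walk runs backward for an end anchor. Taking $c_2=c_1/C_\lambda$ makes the anchors of every unshielded candidate open, by the bound on $p_s$.

An edge is *transparent* if $g(p,q)\ge g_0=c_3\ell^{-d}$ for all its open anchors.

**Lemma 3.** There is $c_3>0$, depending only on $d,\lambda,c_2$, such that for small $\nu$ every edge of a good cell is transparent. (Appendix C.)

*Step 2: equal weights.* A candidate with open anchors on a transparent edge is declared *active* with probability $g_0/g(p,q)$. Freeze all other candidates. Each active path now has weight $g_0\Pi_{pq}$.

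*Step 3: a table of paths.* For each pair $(p,q)$ of active anchors on a transparent edge, record a path $z_{pq}$. Use the actual path if $p$ and $q$ are matched. Otherwise use an independent sample from $\Pi_{pq}$, called a *ghost*. Freeze this table without recording which entries are actual.

An edge is *usable* if it is transparent and none of its paths $z_{pq}$ meets an inactive candidate or a path $z_{p'q'}$ with $p'\ne p$ and $q'\ne q$. This depends only on frozen data. Finally, freeze the actual paths on unusable edges, and call all frozen data $\zeta$.

Given $\zeta$, the remaining anchors are matched uniformly along usable edges. Indeed, every such matching is free of collisions and has the same weight. Let $A_u$ and $B_v$ count these anchors, and let $I_e$ count the matched pairs on $e$. There are $\prod A_u!\prod B_v!/\prod I_e!$ matchings with a given $I$. Hence $I$ has conditional weight

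$$w(I)=\prod_e\frac1{I_e!},\qquad \sum_vI_{uv}=A_u,\qquad\sum_uI_{uv}=B_v,\tag{9}$$

with $I_e=0$ on unusable edges. Write $Y(A,B)=\sum_Iw(I)$ and $\underline I(u)=\min_vI_{uv}$, the minimum running over all edges at $u$.

**Lemma 4.** Given $M$ and $\varepsilon>0$, the constants can be chosen so that for every $S\subset\mathbb L$,

$$P\big(\underline I(u)\le2M\text{ for all }u\in S\big)\le\varepsilon^{|S|}.\tag{10}$$

*Proof.* Fix the constants of Lemmas 2 and 3 for a small $\varepsilon'$. Condition on a history in which all cells within distance 20 of $u$ are good.

By G1, G2, G4 and G5, each edge at $u$ has at least $N_-/2$ unshielded pieces starting in its core. Each independently becomes a candidate with probability at least $\kappa/2$. It is then active with probability at least $c_3/C_\lambda$. For $\lambda'$ large, every edge at $u$ therefore has more than $2M$ active paths, except with probability $\varepsilon'/2$.

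We next show that the edges at $u$ are usable with probability $1-o(1)$. Actual paths never meet, so there are two cases.

*A ghost meets an actual path.* The ghost runs from the start of a candidate $z_1$ to the end of another candidate $z_2$. Only meetings with a third candidate matter. There are at most $C\mathcal N^2$ nearby choices of $z_1,z_2$, and the ghost law is at most $g_0^{-1}$ times the free path weight.

Fix a path that meets the history outside $z_1,z_2$, and choose one meeting point. The path can avoid the frozen part of Step 1 only if that point lies on a third candidate. Three distinct nonzero labels are then required, which has probability at most $4\kappa^3$. The total probability is at most $C_\lambda\mathcal N^2\kappa^3/c_3=o(1)$.

*Two ghosts meet.* By G6, with probability $1-o(1)$, distinct nearby start anchors at equal times are more than $\ell/\log\ell$ apart. The same holds for end anchors.

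On each half of a slab, the law of a ghost is at most $C_\lambda/c_3$ times that of a free walk run from the adjacent slab boundary. This walk starts at the anchor if the ghost has one there, and uniformly in its confining cube otherwise. Two free walks with initial difference $r$ meet by time $T$ with probability at most

$$\int_0^{2T}p_{2s}(r)\,ds\Big/\int_0^Tp_{2s}(0)\,ds .$$

For $|r|\ge\ell/\log\ell$ this is $o(1)$; in $d=2$ it is $O(\log\log\ell/\log\ell)$. Uniform starting points are this far apart with probability $1-o(1)$. The expected number of nearby pairs of ghosts is bounded as $\nu\to0$, so this case also has probability $o(1)$.

Thus $\underline I(u)\le2M$ has conditional probability at most $\varepsilon'$. The construction is local, so these events are conditionally independent on sparse sets.

Each cell with $\underline I(u)\le2M$ now has one of boundedly many causes: this auxiliary failure, or a first failing condition at a specified nearby cell. Assign causes to the cells of $S$ and keep a sparse subset of size at least $c|S|$ with a common cause. Lemma 2 gives the bound $(C\varepsilon'^c)^{|S|}$. ∎

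### C. Long-range order

For a cell $x=(\bar x,k)$, let $v(x)=(\bar x,k+1)$. Unit vectors are written $1_x$ and $1_v$.

**Lemma 5.** There are $M,\varepsilon$, depending only on $d$, for which (9) and (10) imply the following when $n$ is large. Let $x\ne y$ be cells at distance at least $n/4$ from the boundary of $\mathbb L$, with $|x_k-y_k|\le|x_1-y_1|/2$ for $k\ge2$. Then

$$E\,\frac{Y(A-1_x,B-1_{v(y)})+Y(A-1_y,B-1_{v(x)})}{Y(A,B)}\ge\frac13 .\tag{11}$$

(Appendix D.)

*Proof of Theorem 2.* Choose $M,\varepsilon$ from Lemma 5. Then fix, in order, $\varepsilon'$; $\lambda,\delta$; $c_1,c_2,c_3$; $\lambda'$; and $\nu_0$. Define

$$G(p,q)=Z^{-1}{\rm Tr}\big(e^{-(\beta-T)H}b_q^\dagger e^{-TH}b_p\big)\ge0 .$$

Take $x,y$ at equal times. Given $\zeta$, leave one start anchor $p$ in $x$ and one end anchor $q$ in $v(y)$ unmatched, and match the rest. This produces a history contributing to $G(p,q)$. Summed over $p,q$ and the matchings, its weight relative to the complete matchings is

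$$g_0^{-1}\,Y(A-1_x,B-1_{v(y)})/Y(A,B).$$

The same weighted objects arise by applying Steps 1–3 to histories with these two sources. One treats $p,q$ as active anchors and requires label 1 at $p$ and label 0 at $q$. Every step is a probability kernel, and the label at $p$ has probability $\kappa$. Therefore

$$E\,\frac{Y(A-1_x,B-1_{v(y)})}{Y(A,B)}\le\kappa g_0\sum_{p\in x,\ q\in v(y)}G(p,q).$$

At least $c(L/\ell)^{2d}$ equal-time pairs satisfy the conditions of Lemma 5. Summing (11) over them gives

$$\sum_{p,q}G(p,q)\ge\frac{c(L/\ell)^{2d}}{\kappa g_0}\ge cL^{2d}\frac\nu\sigma .$$

The left side is a convex function of the time separation on $[0,\beta]$. Since $[b_i,b_i^\dagger]\le1$, both endpoint values are at most $\sum_{i,j}\langle b_i^\dagger b_j\rangle+L^d$. This proves the first inequality of (3) for large $L$. The second follows from $b_i^\dagger b_j+b_j^\dagger b_i\le m_i+m_j$, and the third from Lemma 1. ∎

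## VI. Discussion and conclusion

The model of Ref. [1] has an open region of parameters with trimer condensation and exponentially decaying atom and pair correlations. In $d=2$, the Mermin-Wagner theorem excludes this order at fixed positive temperature.

Equations (1) and (7) show that the ground state is empty when $\tau\le c\Delta$ and $\nu<-C\tau^2/\Delta$. Theorem 2 starts at $\nu=\tau^2/(\delta\Delta)$. Under (4) and for small $\tau$, the passage from the empty phase to the TSF therefore occurs within $O(\tau^2/\Delta)$ of the band edge.

The constants are not optimized. The proof does not reach intermediate trimer densities, bound the superfluid stiffness, or decide the order of the transition to the atom superfluid.

## Appendix A: Local densities

Let $m_*$ and $D_*$ be the largest expectations of $m(Q)$ and $D(Q)$ over cubes of side $\ell/8$. We use (6) with both Hamiltonians equal to $H'$. Each entropy error is at most $C\ell^d/\beta\le C\delta\nu\mathcal N$.

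*Defects.* Apply defect removal on a cube attaining $D_*$. The bound (7) also holds for $\Phi^*V'_{ij}$, since $\Phi^*m_i\le m_i$ and $\Phi^*D_i\le D_i$. Thus

$$\Delta D_*/2\le C\theta\Delta D_*+C\theta^{-1}\delta\nu m_*+C\delta\nu\mathcal N .$$

A small fixed $\theta$ gives $\Delta D_*\le C\delta\nu(m_*+\mathcal N)$. By (7), the same bound holds for the $V'$ terms in boundedly many cubes, before or after each channel below.

*Upper bound.* Consider *damping*, with Kraus operators $1-(1-\chi_i)m_i$ and $\sqrt{1-\chi_i^2}\,b_i$, where $0\le\chi_i\le1$. Its adjoint sends $b_i\to\chi_ib_i$ and $m_i\to\chi_i^2m_i$, and fixes $u_i'$. Hence

$$K-\Phi^*K=\sum_{\langle ij\rangle}(1-\chi_i\chi_j)K_{ij}+\sum_i\chi_i(\nabla^2\chi)_i\,m_i .\tag{A1}$$

Take $\chi=0$ on a cube $Q$ attaining $m_*$, and $\chi=1$ outside its triple, with $|\nabla^2\chi|\le C\ell^{-2}\le C\nu$. The kinetic energy inside $Q$ then satisfies $\langle K_Q\rangle\le C\nu(m_*+\mathcal N)$.

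Following the cell method of Ref. [8], divide $Q$ into boxes with sides between $r$ and $2r$. The effective resistance between two points of a box is at most $C/\sigma$.

Let $\Psi$ have $k\ge2$ trimers in the box. For each configuration $\eta$ with $k-1$ trimers there, the function $i\mapsto(b_i\Psi)(\eta)$ vanishes at an occupied site. Its squared norm is therefore at most $Cr^d/\sigma$ times its Dirichlet form. Summing over $\eta$ and over boxes gives

$$K_Q\ge c\sigma r^{-d}\big[m(Q)-C(\ell/r)^d\big].$$

Choose $r^d$ to be approximately a small constant times $\sigma/\nu$. Comparing the two bounds on $K_Q$ gives $m_*\le C\mathcal N$.

*Lower bound.* For any $Q$, damp with $\chi=1$ near and outside its boundary and $\chi=0$ on its central half. By (A1), the energy rises by at most $C\nu\langle m(Q)\rangle+C\delta\nu\mathcal N$.

Next replace the state in the interior of the central half by a defect-free trial state with at most $C\mathcal N$ trimers on average and

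$$\Big\langle K-\tfrac\nu2\sum m_i\Big\rangle\le-c\nu\mathcal N .\tag{A2}$$

The neighboring sites contain no trimers, so $K$ is evaluated with Dirichlet conditions. Then (6) gives $0\le C\nu\langle m(Q)\rangle+C\delta\nu\mathcal N-c\nu\mathcal N$, which proves the lemma.

It remains to construct the trial state. Let $0\le f\le1$ be a smooth bump in that interior.

For $d\ge3$, use the product of the states $\sqrt{1-\rho f_i^2}\,|0\rangle+\sqrt\rho f_i|3\rangle$. The left side of (A2) is at most $\ell^d(C\rho\ell^{-2}+C\rho^2-c\nu\rho)$. Take $\rho$ to be a small multiple of $\nu$.

For $d=2$, use $k=\lfloor c\mathcal N\rfloor$ trimers with wave function

$$\prod_lf(p_l)\,\min_{l<l'}h(p_l-p_{l'}),\qquad h(p)=\min\Big(1,\frac{2\log(1+|p|)}{\log\ell}\Big).$$

The minimum reduces the squared norm by a fraction at most $Ck^2/\ell=o(1)$, and $\sum|\nabla h|^2\le C\sigma$. The left side of (A2) is thus at most $k(C\ell^{-2}+Ck\sigma\ell^{-2}-\nu/2)$. This proves (A2) for large $\lambda$. ∎

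## Appendix B: Probability of bad cells

For a sparse set, the space-time supports used below are disjoint. Each bound is a product over cells, and we give the factor for one cell.

*G1.* Let $0\le f\le1/4$ be a bump with $|\nabla f|\le C/\ell$, and fix a time $s_*$. On $[s_*-T,s_*]$ put $\phi_i(s)=\pm f_i\,(s-s_*+T)/T$.

The variable $\pm\sum f_im_i(s_*)$ is the integral of $\sum\dot\phi_im_i$ plus the jumps of $\phi\cdot m=\sum\phi_im_i$. Its exponential moment is therefore generated by $e^{\phi\cdot m}He^{-\phi\cdot m}-\dot\phi\cdot m$.

In the Hermitian part, each jump amplitude acquires a hyperbolic cosine. This part is bounded below by a Hamiltonian of Lemma 1, with $v_i=\nu\pm\nu f_i+C\ell^{-2}$ near the support of $f$. Equations (5)–(7) and Lemma 1 bound the two moments by

$$e^{C\mathcal N}\qquad\text{and}\qquad e^{-(c-C/\lambda^2-C\delta)\mathcal N}.$$

For the first, take $f=1/4$ on $R_u^+$. For the second, take $f$ supported in a core and equal to $1/4$ on a cube of side $\ell/8$.

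Markov's inequality gives constants $N_\pm/\mathcal N$, depending only on $d$, with failure bounds $e^{-2\mathcal N}$ and $e^{-c\mathcal N}$. The sums over at most $3/\nu$ grid times and $2^d$ cores are $o(1)$.

*G2.* Multiply the relevant $V$-jumps by $e$ and subtract $\Delta D(R_u^+)/2$ from $H$. The same argument bounds the exponential moment by $e^{C\delta\mathcal N}$. For small $\delta$, the failure bound $e^{C\delta\mathcal N-N_-/8}$ is $o(1)$.

*G3.* By (5), histories with sources $b,b^\dagger$ have total weight at most $Z$. The probability that pieces of prescribed types occur is therefore at most the product of their total weights.

A piece with too many jumps can be trimmed to its first $k=\lfloor8ds_0\rfloor+1$ jumps. For a given initial site, the total weight is at most $C(2ds_0)^k/k!\le C(e/4)^k$. For $d\ge3$, the jump bound implies the cross-section bound.

For $d=2$, divide the grid interval into equal intervals of length $h\asymp s_0^{1/4}$. If $z$ is a free walk, the ranges of $z-X$ on these intervals are independent. Each has mean at most $Ch/\log h$ [9], and is at most one plus a Poisson variable of mean $8h$. Its exponential moment with parameter $h^{-2}$ is thus at most $\exp[C/(h\log h)]$.

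By Jensen's and Markov's inequalities, the cross section exceeds $C\sigma s_0$ with probability at most $\exp(-c\sqrt{s_0}/\log s_0)$. Both failure bounds remain $o(1)$ after summing over sites and grid intervals.

*A deletion bound.* Let $\Xi_u$ count ordered $l$-tuples of distinct pieces in $R_u^+$, with $l\le2$, that run between two given grid times and have a specified local property. Suppose that, for every remaining history, such tuples with endpoints $\mathbf p,\mathbf q$ have total weight at most $k_u(\mathbf p,\mathbf q)$. Then

$$E\prod_{u\in S}\Xi_u\,\mathbf 1_{{\rm G1}(u)}\le\prod_{u\in S}2N_+^l\|k_u\|,\tag{B1}$$

where $\|k_u\|$ is the operator norm.

To prove this, delete the pieces and store their endpoints in an auxiliary space. Deletion is the map $\Psi\mapsto\sum_{\mathbf p}b_{p_1}\cdots b_{p_l}P\Psi\otimes|\mathbf p\rangle$, where $P$ projects on $m(R_u^+)\le N_+$. Its norm is at most $N_+^{l/2}$. At the final time, apply $k_u$ and then the adjoint map.

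Hölder's inequality now gives (B1). Each auxiliary space contributes its dimension to a power at most $2T/\beta$, and this factor is below 2.

*G4.* End each piece at the first grid time after it has moved a distance $\ell/8$. By G3 it is still in $R_u^+$. For each such time, the kernel is bounded by a convolution kernel whose norm is $e^2$ times the corresponding exit probability. By Doob's inequality these norms sum to at most $C/\lambda^2$. Thus (B1) and Markov's inequality give the factor $CN_+/(\lambda^2N_-)$.

*G5.* By definition, the kernel of shielded pieces is at most $c_1\ell^{-d}$ pointwise. Its norm is at most $Cc_1$, which gives the factor $Cc_1N_+/N_-$.

*G6.* The kernel is at most $C_\lambda\ell^{-2d}$ and is supported on a fraction $O((\log\ell)^{-d})$ of its entries. Its Hilbert-Schmidt norm is at most $C_\lambda/\log\ell$, which gives the factor $C_\lambda/\sqrt{\log\ell}$.

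Every factor can be made smaller than $\varepsilon'$ with the constants chosen in the stated order. ∎

## Appendix C: Transport among obstacles

Let $R^\circ$ be the cube of side $3\ell$ concentric with $R_u$. After time $T/4$, the killed walk from an open anchor has mass at least $c_2$ in $R^\circ$ and density at most $C_\lambda\ell^{-d}$. Its density is therefore at least $c_2/(2|R^\circ|)$ on at least $2\alpha\ell^d$ sites, for some $0<\alpha<1$ depending on $c_2$ and $\lambda$.

Divide the time between these initial and final periods into windows of length $T'=T/n_w$, with $n_w$ a large even constant. Let $g'$ be the kernel over one window of walks that stay in $R_u$ and avoid the whole history. We claim that for some $c'>0$ independent of $\nu$,

$$\sum_{p\in P,\,q\in Q}g'(p,q)\ge c'\ell^d\qquad\text{if }P,Q\subset R^\circ,\quad|P|,|Q|\ge\alpha\ell^d.\tag{C1}$$

Choose $y$ uniformly in $[-4\ell,4\ell]^d\cap\mathbb Z^d$. Let $X'$ make $|y_k|$ jumps in direction ${\rm sgn}(y_k)e_k$, for each $k$, at independent uniform times in the window. Consider the path $p+X+X'$.

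Require $X$ to stay within $\ell/4$ of the origin and to make at most $T'+\ell$ jumps in each direction. For large $n_w$ this has probability at least $1/2$. Summed over $p\in P$, the paths that also end in $Q$ have mass at least $c\alpha^2\ell^d$. They stay in $R_u$, because each coordinate of $X'$ is monotone.

Adding $k$ uniform points to a Poisson process of mean $T'$ has relative density $N!/[(N-k)!\,T'^k]$, where $N$ is the total count. Our paths therefore have density at most

$$(1+5\ell/T')^{4d\ell}\le\exp(C\lambda^2n_w)$$

relative to the free walk.

It remains to discard paths that meet the history. Summed over $p$, the probability of meeting an obstacle $z$ is the expected range of $z-X-X'$. There are three kinds of obstacle.

1. *Pieces spanning a grid interval.* By G1 and G3, at most $N_+$ of them visit $R_u$ in each interval. Given $X'$, the range is at most that of $z-X$ times one plus the number of jumps of $X'$ in the interval. This factor has mean at most 2. The total over the window is at most $C\sigma N_+T'\le C\ell^d/n_w$.
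2. *Pieces that begin or end at a $V$-jump within a grid interval.* By G2 and G3, these contribute at most $Cs_0\mathcal N=o(\ell^d)$.
3. *Defects.* By G2, these contribute at most $C\mathcal N(1+1/\Delta)=o(\ell^d)$, since $\Delta\ge\sqrt\nu$.

For large $n_w$ and small $\nu$, less than half the mass is lost. This proves (C1).

By (C1), a density at least $h_0$ on $\alpha\ell^d$ sites of $R^\circ$ becomes at least $3^{-d}c'h_0$ after one window, except on fewer than $\alpha\ell^d$ sites. Iterate over the at most $2n_w$ windows. The resulting set shares at least $\alpha\ell^d$ sites with the set obtained backward from the end anchor. Summing over these sites gives $g(p,q)\ge c_3\ell^{-d}$. ∎

## Appendix D: Long-range order of the flows

Cells are adjacent when their distance is one.

### 1. Random routes

Put $n_0=|x_1-y_1|$. For each $k\ge0$ and each multiple $z$ of $2^k$ with $[z-2^k,z+2^k]\subset[0,n_0]$, take an independent $\xi_{k,z}$ uniform in $[-1,1]^{d'-1}$. Define

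$$\Theta(i)=\frac1{30}\sum_{k,z}2^{3k/4}\,\xi_{k,z}\,\big(1-|i-z|/2^k\big)_+ .$$

This function is $1/2$-Lipschitz, vanishes at both ends, and is $O(n_0^{3/4})$. Rounding $x+i(y-x)/n_0+(0,\Theta(i))$ down gives a path $\gamma_i$ from $x$ to $y$ in $\mathbb L$.

For an independent copy $\gamma'$, let $r_i=|\gamma_i-\gamma_i'|$. We claim that for a small constant $\eta>0$,

$$E\exp\Big(\eta\sum_ie^{-r_i}\Big)\le2 .\tag{D1}$$

The left side is at most $\sum_S(2\eta)^{|S|}E\prod_{i\in S}e^{-r_i}$. For $i\in S$, let $i^-$ be the preceding element of $S$, or zero if there is none. Put $h_i=\min(i-i^-,n_0-i)$.

If $h_i\ge2$, take the largest $k$ with $2^{k+1}\le h_i$ and the multiple $z$ of $2^k$ nearest to $i$. The coefficient of $\xi_{k,z}$ is at least $ch_i^{3/4}$ at $i$, and it vanishes at earlier points of $S$.

Integrate these variables in decreasing order of $i$. Since $d'-1\ge2$, this gives

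$$E\prod_{i\in S}e^{-r_i}\le\prod_{i\in S}C(1+h_i)^{-3/2}.$$

Summing over $S$ gives at most $\sum_k(C\eta)^k$, which proves (D1).

### 2. Detours

For $\mathcal B\subset\mathbb L$, let $N(\gamma,\mathcal B)$ consist of $\gamma$, the components of $\mathcal B$ that meet $\gamma$, and the neighbors of those components. It increases with $\mathcal B$. Call $\mathcal B$ *passable* if no component contains $x$ or $y$ or separates them.

Timár [10] proves the following for graphs whose cycle space is generated by triangles, as here. The vertices adjacent to a connected set and lying in one component of its complement form a connected set.

For passable $\mathcal B$, we can therefore bypass each component between the first and last visits of $\gamma$ to it. So $N(\gamma,\mathcal B)\setminus\mathcal B$ contains a simple path from $x$ to $y$. Let $\Gamma(\gamma,\mathcal B)$ be the first such path in a fixed ordering. Define

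$$\Omega(\mathcal B)=E_{\gamma,\gamma'}\exp\Big(\frac8M\,|N(\gamma,\mathcal B)\cap N(\gamma',\mathcal B)|\Big).$$

Let $\mathcal G$ be the event that $\mathcal B=\{u:\underline I(u)\le2M\}$ is passable and $\Omega(\mathcal B)\le8$. We show that $P(\mathcal G)\ge1/2$.

An obstructing component of size $s$ either lies within distance $s$ of $x$ or $y$, or has $s\ge n/2$. By (10) and the bound $C^s$ on connected sets through a given point, this has probability at most $1/4$ for small $\varepsilon$ and large $n$.

Next join points of $\mathcal B$ at distance at most two. The overlap in $\Omega$ is at most $|\gamma\cap\gamma'|+3^{d'}\sum|\mathcal C|$, summed over the resulting clusters $\mathcal C$ that lie within distance one of both routes.

For $M\ge8\cdot3^{d'}$, expand over disjoint families of such sets and use (10). The mean of the cluster factor is at most $\exp\sum_{\mathcal C}(e\varepsilon)^{|\mathcal C|}$. Such a set within distance one of $\gamma_i$ has size at least $r_i/4$, so the exponent is at most $C\varepsilon\sum_ie^{-r_i}$.

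Choose $8/M+C\varepsilon\le\eta$. Then (D1) gives $E\,\Omega\le2$, and Markov's inequality gives $P(\mathcal G)\ge1/2$.

### 3. The second moment

Fix $\zeta$. Any two adjacent cells $u,u'$ share an end class $v$; fix one for each pair. Represent a step $u\to u'$ by adding one to $I_{uv}$ and subtracting one from $I_{u'v}$. A simple path $\Gamma$ from $x$ to $y$ then changes $A$ by $1_x-1_y$ and fixes $B$. It changes each $I_e$ by at most one, and only at cells of $\Gamma$.

Choose independent thresholds $\theta_u$ uniformly in $\{M,\dots,2M-1\}$. Put $\mathcal B_\theta(I)=\{u:\underline I(u)<\theta_u\}$ and

$$f(I)=E_{\theta,\gamma}\sum_{I^1\in\mathcal G}w(I^1)\,\mathbf 1\big[I=I^1+\Gamma(\gamma,\mathcal B_\theta(I^1))\big].$$

Then $\sum_If(I)=Y(A,B)\,P(\mathcal G\mid\zeta)$.

Let $Y_+$ be the weight of flows with sums $(A+1_x-1_y,B)$ and $\underline I(x)\ge1$. Define $Y_-$ with $x$ and $y$ interchanged. We claim

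$$\sum_If(I)^2/w(I)\le8Y_- .\tag{D2}$$

By Jensen's inequality, we may use the same $\theta$ in both factors of $f$. A term then has $I=I^1+\Gamma_1=I^2+\Gamma_2$, with independent routes $\gamma,\gamma'$. The flow $I^0=I-\Gamma_1-\Gamma_2$ is nonnegative and contributes to $Y_-$.

The factorials cancel exactly on edges that are not changed by both paths. Each remaining edge costs at most $1+1/M$. Hence

$$\frac{w(I^1)w(I^2)}{w(I)}\le w(I^0)\,(1+1/M)^{2|\Gamma_1\cap\Gamma_2|}.\tag{D3}$$

Put $\mathcal B^0=\{u:\underline I^0(u)<2M\}$. This set contains $\mathcal B_\theta(I^1)$ and $\mathcal B_\theta(I^2)$, and it is contained in $\{u:\underline I^1(u)\le2M\}$. It follows that $\Omega(\mathcal B^0)\le8$ and

$$\Gamma_1\subset N_1=N(\gamma,\mathcal B^0),\qquad\Gamma_2\subset N_2=N(\gamma',\mathcal B^0).$$

We count the pairs $(\Gamma_1,\Gamma_2)$ compatible with given $I^0,\theta,\gamma,\gamma'$. The path $\Gamma_1$ is determined by $\mathcal B_\theta(I^0+\Gamma_2)\cap N_1$. This set can differ from $\mathcal B_\theta(I^0)\cap N_1$ only at cells of $N_1\cap N_2$ with

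$$\theta_u\in\{\underline I^0(u),\ \underline I^0(u)+1\}.$$

The same holds for $\Gamma_2$. Each such cell contributes a factor at most 4, and the displayed condition holds independently with probability at most $2/M$. The mean number of pairs is thus at most $(1+6/M)^{|N_1\cap N_2|}$.

Together with (D3), this bounds the contribution of $I^0$ by $w(I^0)\,\Omega(\mathcal B^0)\le8w(I^0)$. This proves (D2).

The support of $f$ has weight at most $Y_+$. By Cauchy-Schwarz,

$$Y(A,B)\,P(\mathcal G\mid\zeta)\le\sqrt{8Y_+Y_-}\le\sqrt2\,(Y_++Y_-).$$

Subtracting one from $I_{x\,v(x)}$ is injective and does not decrease $w$. Therefore $Y_+\le Y(A-1_y,B-1_{v(x)})$, and likewise $Y_-\le Y(A-1_x,B-1_{v(y)})$. Dividing by $Y(A,B)$ and averaging over $\zeta$ proves (11). ∎
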